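\documentclass[11pt, a4paper]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{blocklemma}{Lemma \ref{lem:blocks}}
\newtheorem*{permlemma}{Lemma \ref{lem:perms}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newtheorem*{open}{Open problem}

\newcommand{\conn}{\mathrm{Conn}}
\newcommand{\perm}{\mathrm{Perm}}
\newcommand{\jj}{{\mathcal J}}

\title{The constant-depth complexity \\ of small-distance connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, for each fixed $d \ge 2$ and up to a constant factor in the exponent, the size of depth-$d$ circuits deciding whether two vertices of an $n$-vertex graph are at distance at most $k$. The size is $n^{\Theta(k^{1/\lfloor d/2 \rfloor})}$ for $k \le (\log n)^{\lfloor d/2\rfloor}$. For graphs made of $k$ successive permutations it is $n^{\Theta(k^{1/(d-1)})}$, for $k$ up to a power of $n$. In both cases, the exponent in earlier lower bounds was at most about the square root of the correct one.

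We also deduce that the usual speed-up of nondeterministic space-bounded computations by alternations is optimal relative to an oracle.
\end{abstract}

This paper is concerned with a problem about bounded-depth circuits which goes back to Ajtai \cite{ajtai}:
\begin{equation}\label{eqn:question}
\tag{$\star$}
\parbox{0.8\textwidth}{How large must a circuit of depth $d$ be in order to decide whether two given vertices of an $n$-vertex graph are joined by a path of length at most $k$?}
\end{equation}
Here $d$ is a constant and $k$ is small in comparison with $n$. We call this decision problem $\conn(n,k)$. It has a much-studied deterministic special case, $\perm(n,k)$, which asks whether a product of $k$ permutations of an $n$-element set fixes a given point.

Cutting the path into pieces recursively gives circuits of size $n^{O(k^{1/\lfloor d/2\rfloor})}$ for $\conn(n,k)$ and $n^{O(k^{1/(d-1)})}$ for $\perm(n,k)$. Ajtai showed that polynomial size is impossible once $k$ is unbounded. Beame, Impagliazzo and Pitassi \cite{bip} proved a lower bound of $n^{\Omega(k^{\exp(-O(d))})}$ for both problems, for $k \le \log n$. The strongest bounds for fixed depth that we know of are
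\begin{itemize}
\item $n^{\Omega(k^{1/d})}$ for $\conn(n,k)$, $k \le n^{1/5}$, due to Chen, Oliveira, Servedio and Tan \cite{cost};
\item $n^{\Omega(k^{1/(2d-2)})}$ for $\perm(n,k)$, with $k$ growing very slowly, which follows from Rossman's work on formulas \cite{rossman24}, building on \cite{rossman18}.
\end{itemize}
Both papers leave a gap in the exponent which is at least quadratic.

Below, we show that the recursive constructions are optimal at every fixed depth. For $\conn(n,k)$ our result covers $k \le (\log n)^{\lfloor d/2 \rfloor}$, which includes the range treated in \cite{bip}; for larger $k$, question \eqref{eqn:question} remains open. For $\perm(n,k)$ it covers all $k$ up to a power of $n$.

The upper bounds are circuit versions of Nepomnja\v{s}\v{c}i\u{\i}'s trade of time for alternations \cite{nepomnjascii}. Ko{\l}odziejczyk \cite{kolodziejczyk} showed that containments which trade time for alternations lead to end-extensions of models of weak arithmetic, and he studied such containments relative to an oracle. Our method for $\conn(n,k)$ resembles the one he used for the latter purpose; the end-extensions themselves play no part in our proofs. A Sipser function is written into the input, and successive block restrictions preserve it while flattening every computation with fewer alternations. As in \cite[Sections 4 and 5]{kolodziejczyk}, the blocks are of very different sizes, and the small ones are handled by brute force.

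The particular Sipser function we need, with narrow conjunctions and wide disjunctions, is essentially that of \cite{cost}, and so is its reduction to connectivity. In \cite{cost}, two layers of the function are spent on each layer of the circuit. We spend only one. The new ingredient is a class of functions, called robust juntas below, which describes the circuit halfway through a step, when its gates need not have shallow boolean decision trees. For $\perm(n,k)$, the new ingredient is a switching lemma proved by relabelling points instead of extending restrictions. We also rely on H{\aa}stad's block restrictions \cite{hastad}, on Razborov's encoding argument \cite{razborov}, on projections as in \cite{hrst}, and on a counting argument from \cite{hjp}.

Section 1 fixes conventions and recalls the upper bounds. Section 2 explains the basic observation in the setting of depth three. The lower bounds for graphs and for permutations are proved in Sections 3 and 4, and Section 5 draws the consequence for time hierarchies. The two switching lemmas used along the way are proved in Section 6. We end with a few remarks in Section 7.

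\section{Preliminaries}

We write $[n]$ for $\{0,\ldots,n-1\}$ and $S_n$ for the set of permutations of $[n]$. Logarithms are to base $2$.

Circuits have $\wedge$ and $\vee$ gates of unbounded fan-in. Negations may occur anywhere and are not counted in the depth or in the \emph{size}, which is the number of gates. In lower bound proofs, we may thus assume that every gate is a disjunction of variables, earlier gates and their negations, and that the output is a gate or its negation.

An \emph{$s$-DNF} is a disjunction of \emph{terms}, each a conjunction of at most $s$ literals. If a function has a decision tree of height $s$, then both the function and its negation are $s$-DNFs. A \emph{projection} substitutes a constant or a new variable for each variable, possibly using the same new variable many times.

The problem $\conn(n,k)$ has one variable for each possible edge. Everything we say applies to both directed and undirected graphs. The problem $\perm(n,k)$ has a variable for each statement $\pi_v(a) = b$, where $1 \le v \le k$ and $a,b \in [n]$. A circuit for it has to decide whether $\pi_k \cdots \pi_1(0) = 0$, and needs to be correct only when $\pi_1,\ldots,\pi_k \in S_n$.

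The following is well known.

\begin{proposition}\label{prop:upper}
Fix $d \ge 2$. For $k \le n$, there are depth-$d$ circuits of size $n^{O(k^{1/\lfloor d/2\rfloor})}$ for $\conn(n,k)$ and of size $n^{O(k^{1/(d-1)})}$ for $\perm(n,k)$.
\end{proposition}

\begin{proof}
A statement ``$a$ is within distance $\ell$ of $b$'', for $\ell \le q^j$, is a disjunction over $q-1$ intermediate vertices of conjunctions of $q$ such statements with distances at most $q^{j-1}$. This gives depth $2j$ and size $n^{O(q)}$.

Similarly, the statement that a product of at most $q^j$ consecutive permutations maps $a$ to $b$ is a disjunction, over all sequences of intermediate values ending in $b$, of conjunctions of $q$ statements about shorter products. Its negation has the same form, with sequences not ending in $b$. By induction on $j$, the statement has circuits of depth $j+1$ with either kind of gate on top: use circuits with $\wedge$ on top for the shorter products, and merge the conjunctions.
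\end{proof}

\section{Simplest case}

We identify a boolean assignment with the set of variables that it makes true. A set $X$ is a \emph{minimal zero} of $D$ if $D(X) = 0$ but $D(P) = 1$ for every $P \subsetneq X$. The next lemma is in essence an argument of H{\aa}stad, Jukna and Pudl\'ak \cite{hjp}.

\begin{lemma}\label{lem:zeros}
An $s$-DNF has at most $s^u$ minimal zeros of size $u$.
\end{lemma}

\begin{proof}
Let $X$ be such a zero, and start with $P = \emptyset$. As long as $P \subsetneq X$, some term is true at $P$. The first such term is false at $X$, so it contains the negation of a variable from $X \setminus P$. Add that variable to $P$. The set $X$ is determined by the positions of the $u$ added variables in their terms.
\end{proof}

Consider the conjunction of $u$ disjoint disjunctions of $w$ variables each. It has $w^u$ minimal satisfying sets, all of size $u$. If it is written as $\neg D_1 \vee \ldots \vee \neg D_S$, where the $D_i$ are $s$-DNFs, then each of these sets is a minimal zero of some $D_i$. Hence $S \ge (w/s)^u$.

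This is a lower bound for depth three with small bottom fan-in. For greater depths, we will use it in the following form: if the negation of a narrow DNF accepts a random choice of one variable from each disjunction, then it almost always accepts some proper subset of that choice as well.

\section{The case of arbitrary graphs}

\begin{theorem}\label{thm:graphs}
Let $d \ge 2$ and $h = \lfloor d/2 \rfloor$. There is $c$ such that for $n \ge c$ and $c \le k \le (\log n)^h$, every depth-$d$ circuit for $\conn(n,k)$ has size at least $n^{k^{1/h}/c}$.
\end{theorem}

Let $F = F(h,u,w)$ be the following read-once formula. It has $2h+2$ alternating layers, with $\vee$ at the top and $\wedge$ at the bottom. Every $\vee$ has fan-in $w^4$. The $\wedge$ gates in the bottom layer have fan-in $2$, and all other $\wedge$ gates have fan-in $u$. For $3 \le u \le w$, the formula has fewer than $w^{5h+5}$ variables.

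\begin{lemma}\label{lem:sipser}
Let $h,s \ge 1$, $u = 14hs$ and $w \ge 2^{10u}$. Every circuit of depth at most $2h+1$ computing $F(h,u,w)$ has size greater than $w^{s/2}/4$.
\end{lemma}

The theorem follows quickly from the lemma, whose proof takes up the rest of this section. Interpret variables as edges, $\wedge$ as series composition and $\vee$ as parallel composition. This turns $F$ into a graph with two terminals, at most $w^{5h+5}$ vertices and no multiple edges. If a set of edges satisfies $F$, it contains a path of length $2u^h$ between the terminals. Otherwise, it contains no path between them at all.

Put $w = \lfloor n^{1/(5h+5)} \rfloor$ and $s = \lfloor \epsilon k^{1/h} \rfloor$. Since $k^{1/h} \le \log n$, we can choose $\epsilon > 0$, depending only on $h$, so that $2u^h \le k$ and $2^{10u} \le w$. A circuit for $\conn(n,k)$ then restricts to a circuit for $F$, and Lemma \ref{lem:sipser} gives Theorem \ref{thm:graphs}.

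We will consider functions of finitely many \emph{blocks}. Each block $b$ has a \emph{state} $z_b \subseteq [u]$, which lists the true inputs of some $\wedge$ gate. The state $[u]$ is called \emph{full}. A \emph{block decision tree} learns the entire state of a block in one query.

\begin{definition}
A \emph{robust $s$-junta} is a boolean function $J$ of the states of at most $s$ blocks with the following property. Whenever $J(z) = 1$ and $z_b$ is full, $z_b$ can be replaced by some state which is not full so that the value of $J$ remains $1$.
\end{definition}

For example, if $s < u$, then a conjunction of at most $s$ conditions of the form $i \in z_b$ or $i \notin z_b$ is a robust $s$-junta: remove from $z_b$ an element which is not mentioned.

A \emph{random restriction} $\rho$ treats the blocks independently. With probability $1/w$, a block is left \emph{live}. Otherwise, it is given a uniformly random state which is not full. We postpone the proof of the corresponding switching lemma to Section \ref{sec:switching}.

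\begin{lemma}\label{lem:blocks}
Let $w \ge 2$ and let $f$ be a disjunction of robust $s$-juntas. With probability at least $1 - (4s4^u/w)^s$, the function $f|_\rho$ has a block decision tree of height less than $s$.
\end{lemma}

Now suppose that there are $N$ blocks, and that each block $b$ has its own $uw$ boolean variables, divided into $u$ groups of size $w$. A \emph{selection} $\ell$ picks one variable $\ell(b,i)$ from each group. It turns a function $D$ of the variables into a function $D^\ell$ of the states: the variable $\ell(b,i)$ is true exactly if $i \in z_b$, and all unselected variables are false. If $D$ is an $s$-DNF and $s<u$, then $D^\ell$ is a disjunction of robust $s$-juntas by the example above, and it remains one after any restriction. The main step of our proof is to get the same for the negation.

\begin{lemma}\label{lem:negation}
Let $w \ge 2$, $s < u$, and let $D$ be an $s$-DNF. Choose a uniformly random selection $\ell$ and, independently, a random restriction $\rho$. With probability at least
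\[1 - (4s4^u/w)^s - (N2^u)^s (s/w)^u,\]
the function $\neg D^\ell|_\rho$ is a disjunction of robust $s$-juntas.
\end{lemma}

\begin{proof}
For a set $B$ of at most $s$ live blocks and an assignment $z$ of states to $B$, let $J_B(z) = 1$ if $D^\ell|_\rho$ is $0$ on all extensions of $z$. Clearly, $J_B$ implies $\neg D^\ell|_\rho$. If $D^\ell|_\rho$ has a block decision tree of height less than $s$, then in fact
\[\neg D^\ell|_\rho = \bigvee_B J_B.\]
In view of Lemma \ref{lem:blocks}, it remains to bound the probability that some $J_B$ is not robust.

Fix $\rho$. A failure of robustness is witnessed by a triple $(B,z,b)$ with $b \in B$ and $z_b$ full. Such a triple can be given by a list of $s$ blocks with their states, beginning with $b$ and possibly containing repetitions. So there are at most $(N2^u)^s$ triples. Fix one of them, and fix $\ell$ on all blocks other than $b$.

Each term of $D$ has an inner part, made of the variables of $b$, and an outer part. Keep those terms whose outer part can be satisfied, given $\ell$, $\rho$ and the states of the blocks in $B \setminus \{b\}$. Let $D'$ be the disjunction of their inner parts. This is an $s$-DNF which does not depend on the selection in $b$. If $b$ is given the state $P$, then $J_B$ takes the value
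\[\neg D'(\{\ell(b,i) : i \in P\}).\]
Thus, our triple witnesses a failure only if $\{\ell(b,i) : i \in [u]\}$ is a minimal zero of $D'$. This set is uniformly distributed among $w^u$ possibilities, so by Lemma \ref{lem:zeros} the probability is at most $(s/w)^u$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sipser}]
Assume that $F$ has a circuit of depth at most $2h+1$ and size $S \le w^{s/2}/4$.

We begin with some estimates. We have $4s4^u \le w^{1/2}$, so the failure probability in Lemma \ref{lem:blocks} is at most $w^{-s/2}$, and this remains true with $2$ in place of $u$. A layer of $\wedge$ gates of fan-in $u$ contains $N \le w^{5h}$ gates, so
\[(N2^u)^s(s/w)^u \le w^{6hs}w^{-u/2} \le w^{-s}.\]
Therefore, when applied to all gates of the circuit at once, Lemma \ref{lem:blocks} fails with probability at most $1/4$, and Lemma \ref{lem:negation} with probability at most $1/2$.

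If an $\vee$ gate of the formula has $M \ge w^2$ blocks as inputs, then by the Chernoff bound fewer than $M/2w$ of them stay live with probability at most $e^{-w/8}$. Since $w^{5h+5}e^{-w/8} < 1/4$, each restriction below can be chosen so that this happens at no gate. Starting from $w^4$ blocks, at least $w$ then survive either one or two restrictions.

For $j \le h$, let $G_j$ consist of the top $2j+1$ layers of $F$, with the fan-in of the lowest $\vee$ gates cut down to $w$ and with distinct variables as their inputs. We prove by induction on $i = 0, \ldots, h$ that
\begin{quote}
there is a projection which turns $F$ into $G_{h-i}$ and gives every gate of depth at most $2i+1$ a decision tree of height at most $s$.
\end{quote}

For $i = 0$, regard the bottom $\wedge$ gates of $F$ as blocks, with states contained in $[2]$. A literal is a robust junta, so Lemma \ref{lem:blocks} applies to the gates of depth $1$. Choose a restriction which gives all of them block decision trees of height less than $s$. Each block which is not live makes its $\wedge$ gate false. Now \emph{collapse} the live blocks as follows. Keep exactly $w$ of them under each $\vee$ gate of the next layer, and give the others the empty state. Make each kept block full or empty according to the value of its own new variable. This turns $F$ into $G_h$, and block decision trees into ordinary ones.

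Assume that the statement holds for some $i < h$. Then all gates of depth at most $2i+2$ are $s$-DNFs. Regard the lowest $\wedge$ gates of $G_{h-i}$ as blocks, the groups of a block being the sets of inputs to its $u$ disjunctions. By Lemma \ref{lem:negation}, we can choose a selection and a restriction under which the negation of each of these gates is a disjunction of robust $s$-juntas. The gates themselves also have this form, and so do all literals. Hence, every gate of depth at most $2i+3$ is a disjunction of robust $s$-juntas of the live blocks.

Apply a second restriction to the live blocks. By Lemma \ref{lem:blocks}, it can be chosen so that all gates of depth at most $2i+3$ have block decision trees of height less than $s$. Collapsing the surviving blocks gives the statement for $i+1$.

For $i = h$, we get a decision tree of height at most $s$ for $G_0$. This is impossible, because $G_0$ is a disjunction of $w > s$ variables.
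\end{proof}

\section{The case of permutations}

Lemma \ref{lem:negation} depends on the freedom to delete edges, which we lose when the input has to consist of permutations. By Proposition \ref{prop:upper}, the answer to \eqref{eqn:question} changes accordingly.

\begin{theorem}\label{thm:perms}
Let $d \ge 2$. There is $c$ such that for $c \le k \le n^{1/c}$, every depth-$d$ circuit for $\perm(n,k)$ has size at least $n^{k^{1/(d-1)}/c}$.
\end{theorem}

A \emph{point} is a pair $(v,a)$, where $0 \le v \le k$ is its \emph{column} and $a \in [n]$. An \emph{atom} is a statement $\pi_v(a) = b$, pictured as an edge from $(v-1,a)$ to $(v,b)$. In this section, a \emph{term} is a satisfiable set of atoms. Its \emph{components} are therefore disjoint paths. A decision tree may ask for a value $\pi_v(a)$ or $\pi_v^{-1}(b)$. If a function on $S_n^k$ has a tree of height $t$, then both the function and its negation are disjunctions of terms with at most $t$ atoms.

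Our restrictions fix all but $m$ of the $n$ paths through the input, in the spirit of \cite{bip}. At the same time, they contract stretches of $L$ columns to single columns. A \emph{labelling} is a tuple $g = (g_0,\ldots,g_k) \in S_n^{k+1}$. Let $k' = \lfloor k/L \rfloor$, and view elements of $S_m$ as permutations of $[n]$ fixing every $a \ge m$. For $\tau \in S_m^{k'}$, define $\tau^g \in S_n^k$ by
\[\tau^g_v = \begin{cases} g_v^{-1}\, \tau_{v/L}\, g_{v-1} & \textrm{if } L \textrm{ divides } v, \\ g_v^{-1} g_{v-1} & \textrm{otherwise.} \end{cases}\]
The product of $\tau^g$ equals $g_k^{-1} \tau_{k'} \cdots \tau_1 g_0$. So, if $g_0(0) = g_k(0) = 0$, then $\tau$ and $\tau^g$ are instances with the same answer.

It is essential in the next lemma, also proved in Section \ref{sec:switching}, that neither the height of the tree nor the exponent $100$ depends on $L$.

\begin{lemma}\label{lem:perms}
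Let $1 \le L, s, k < m$ and $m^{100} \le n$. Let $f$ be a disjunction of terms with at most $L$ atoms. For a uniformly random labelling $g$, with probability at least $1 - n^{-s/2}$, the function $\tau \mapsto f(\tau^g)$ has a decision tree of height at most $10s$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:perms}]
Let $s = \lfloor (k/2)^{1/(d-1)}/10 \rfloor$ and $t = 10s$. Put $n_0 = n$ and $n_{i+1} = \lfloor n_i^{1/100} \rfloor$. For $c$ large enough, we have $s \ge 8$ and $k < n_{d-1}$. Let $L_0 = 1$ and $L_i = t$ for $i \ge 1$, and put $k_0 = k$ and $k_{i+1} = \lfloor k_i / L_i \rfloor$. Since $k \ge 2t^{d-1}$, we have $k_{d-1} > t$. It suffices to rule out circuits of size $S < n_{d-1}^{s/4}$.

For $i = 0,\ldots,d-1$, we find an answer-preserving substitution of instances of $\perm(n_i,k_i)$ into the circuit, under which every input variable and every gate of depth at most $i$ has a decision tree of height at most $L_i$. For $i = 0$, the identity will do.

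Given the substitution for $i < d-1$, every gate of depth at most $i+1$ is a disjunction of terms with at most $L_i$ atoms. Apply Lemma \ref{lem:perms} with $L = L_i$ and $m = n_{i+1}$. The probability that its conclusion fails for some gate is at most $Sn_i^{-s/2} < n_i^{-2}$, whereas $g_0(0) = g_{k_i}(0) = 0$ holds with probability $n_i^{-2}$. So some labelling preserves the answer and works for all the gates. Each input variable is still decided by at most one query. This gives the substitution for $i+1$.

At the end, $\perm(n_{d-1},k_{d-1})$ or its negation is a disjunction of terms with at most $t$ atoms. Take an input satisfying one of these terms. As $t < k_{d-1}$, some permutation is not mentioned in the term. By changing that permutation we can change the answer while keeping the term true, a contradiction.
\end{proof}

\section{A relativized result}

We now return to containments between time classes. Let $\mathrm{NTISP}^\alpha(T,n)$ be the class of languages accepted by nondeterministic machines with oracle $\alpha$ in time $O(T)$ and space $O(n)$, where the space bound includes the query tape. The range of $k$ in Theorem \ref{thm:graphs} corresponds to polynomial time bounds.

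\begin{corollary}
Let $h \ge 1$ and let $a$ be rational, $0 < a \le h$. For every oracle $\alpha$,
\[\mathrm{NTISP}^\alpha(n^{1+a},n) \subseteq \Sigma_{2h-1}\textrm{-}\mathrm{TIME}^\alpha(O(n^{1+a/h})).\]
On the other hand, for each rational $b$ with $1 \le b < 1 + a/h$ there is $\alpha$ such that
\[\mathrm{NTISP}^\alpha(n^{1+a},n) \not\subseteq \Sigma_{2h}\textrm{-}\mathrm{TIME}^\alpha(O(n^{b})).\]
\end{corollary}

\begin{proof}
The containment is the usual one. Guess $O(n^{a/h})$ intermediate configurations and universally choose a consecutive pair. Do this $h-1$ times, and then simulate the remaining piece of the computation.

For the second part, view the strings of length $2n$ in $\alpha$ as the edges of a graph on $\{0,1\}^n$. Consider the set of all $1^n$ such that this graph has a path of length at most $n^a$ from $0^n$ to $1^n$. This set is in $\mathrm{NTISP}^\alpha(n^{1+a},n)$. By the standard translation \cite{fss}, the behaviour on $1^n$ of a $\Sigma_{2h}$ machine with time bound $O(n^b)$ is computed by a circuit of depth $2h+1$ and size $2^{O(n^b)}$ in the bits of the oracle. By Theorem \ref{thm:graphs}, a correct circuit needs size $2^{\Omega(n^{1+a/h})}$.

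So, for every large $n$ and every setting of the oracle at lengths other than $2n$, the machine errs on some graph. Treat the clocked machines one after another, each time taking $n$ larger than all lengths relevant to the previous ones.
\end{proof}

Thus, a relativizing argument cannot lower the time exponent in this containment, even at the price of an additional alternation.

\section{The switching lemmas}\label{sec:switching}

Two lemmas are still to be proved. The first one concerns the blocks and restrictions of Section 3.

\begin{blocklemma}
Let $w \ge 2$ and let $f$ be a disjunction of robust $s$-juntas. With probability at least $1 - (4s4^u/w)^s$, the function $f|_\rho$ has a block decision tree of height less than $s$.
\end{blocklemma}

\begin{proof}
We use Razborov's encoding. Order the juntas, and fix for each of them a list of at most $s$ blocks on which it depends. The tree for $f|_\rho$ works in rounds. It finds the first junta which is not identically $0$ under $\rho$ and the answers received so far, and outputs $0$ if there is none. If all blocks of this junta have known states, it outputs $1$. Otherwise, it queries the remaining ones and starts a new round.

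Call $\rho$ \emph{bad} if some branch makes at least $s$ queries. Take such a branch and cut it off after $s$ queries. Let $J_1,\ldots,J_p$ be the juntas met along it, and let $\pi_j$ be the answers obtained in round $j$.

At the start of round $j$, some assignment to the unknown blocks of $J_j$ makes $J_j$ true. By robustness, we can replace the full states in this assignment one by one, so we may assume that there are none. Let $\sigma_j$ be the part of the assignment which concerns the blocks queried in $\pi_j$. For $j < p$, this is the whole assignment.

Put $\rho^* = \rho\sigma_1\ldots\sigma_p$. Each state which is not full has probability at least $2^{-u-1}$, so
\[\Pr[\rho] \le (2^{u+1}/w)^s \Pr[\rho^*].\]
For each of the $s$ queries, record the position of the block in the list for its junta, the answer, and whether the query ends a round. There are at most $(2s2^u)^s$ possible records.

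The record and $\rho^*$ determine $\rho$. Indeed, $J_j$ is the first junta which is not identically $0$ under $\rho\pi_1\ldots\pi_{j-1}\sigma_j\ldots\sigma_p$. Once $J_j$ is known, the record identifies the blocks of round $j$ and lets us replace $\sigma_j$ by $\pi_j$. In this way we find all $s$ blocks, and making them live recovers $\rho$. Summing over the records, the bad restrictions have total probability at most $(4s4^u/w)^s$.
\end{proof}

The second lemma concerns the labellings of Section 4.

\begin{permlemma}
Let $1 \le L, s, k < m$ and $m^{100} \le n$. Let $f$ be a disjunction of terms with at most $L$ atoms. For a uniformly random labelling $g$, with probability at least $1 - n^{-s/2}$, the function $\tau \mapsto f(\tau^g)$ has a decision tree of height at most $10s$.
\end{permlemma}

\begin{proof}
The \emph{$g$-label} of a point $(v,a)$ is $g_v(a)$. The point is \emph{live} if its label is less than $m$, and \emph{dead} otherwise. The \emph{image} of a live point is $(\lfloor v/L\rfloor, g_v(a))$, which is a point of the instance $\tau$. An atom $\pi_v(a) = b$ is \emph{active} if $L$ divides $v$ and both ends are live. An active atom holds in $\tau^g$ exactly if $\tau$ joins the images of its ends. Any other atom holds exactly if its ends have equal labels, regardless of $\tau$.

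Let $\beta$ be a set of atoms about $\tau$. A term is \emph{possible} for $(g,\beta)$ if it holds in $\tau^g$ for some $\tau$ satisfying $\beta$. Each component of a possible term is entirely live or entirely dead. A dead component holds for every $\tau$. A live component has at most $L$ atoms, so at most one of them is active, and the others hold for every $\tau$. If there is an active atom, then every point of the component has the same image as one of the ends of that atom.

Order the terms of $f$. The tree works in stages $e = 1,2,\ldots$, and $\beta_e$ denotes the set of answers received before stage $e$. Let $D_e$ be the first term possible for $(g,\beta_e)$. If there is none, the tree outputs $0$. Call a component of $D_e$ \emph{fresh} if it is live and shares no point with $D_1,\ldots,D_{e-1}$. If $D_e$ has no fresh component, the tree outputs $1$. Otherwise, for the image of each live point of $D_e$, it asks for the at most two neighbours of that image in $\tau$, without repeating earlier questions.

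A live component which is not fresh contains a point whose image has known neighbours. So its active atom, if any, is decided by $\beta_e$, and must be true because $D_e$ is possible. Hence the tree computes $f(\tau^g)$ correctly.

Suppose that on input $\tau$ the tree completes $e$ stages without stopping and meets $q$ fresh components, so that $q \ge e$. We check that it has asked at most $10q$ questions. Consider the graph formed by the live points of $D_1,\ldots,D_e$ and by those atoms of their live components which hold in $\tau^g$. This is a union of disjoint paths with at most $Le \le Lq$ edges in total. Each fresh component adds at most two paths. Any other live component holds entirely and meets an earlier point, so it adds none. Thus, there are at most $2q$ paths. The points of a path with $r$ edges have at most $r/L + 2$ images. Altogether there are at most $5q$ images, and at most two questions for each.

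Call $g$ \emph{bad} if the tree meets at least $s$ fresh components on some input. It suffices to bound the probability that $g$ is bad. For each bad $g$, fix one such run. Let $K_1,\ldots,K_s$ be its first $s$ fresh components, and let $p \le s$ be the stage at which $K_s$ appears. The $K_i$ are pairwise disjoint. The \emph{record} of $g$ consists of:
\begin{itemize}
\item the at most $10s$ answers in $\beta_p$, each with the stage at which it was received;
\item for each $K_i$, its stage, and the columns and labels of its two ends.
\end{itemize}
There are at most $(m^4)^{10s}(m^5)^s = m^{45s}$ records. A record determines $\beta_1,\ldots,\beta_p$. It also determines the label $\lambda_i(v)$ of the point of $K_i$ in each column $v$ which $K_i$ meets, since labels change only across an active atom.

A tuple $J = (j_1,\ldots,j_s)$ of distinct elements of $[n] \setminus [m]$ is \emph{admissible} for $g$ if no $j_i$ is the $g$-label of a point of $D_1,\ldots,D_p$. There are at least $(n - m - 2Ls - s)^s \ge (n/2)^s$ admissible tuples. Given a record, let $\theta_J$ be the operation on labellings which exchanges the labels $\lambda_i(v)$ and $j_i$ in column $v$, for each $i$ and each $v$ where $\lambda_i(v)$ is defined. The exchanges within a column are disjoint, so $\theta_J$ is an involution. Under $\theta_J g$, all points of $K_i$ have the label $j_i$.

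\begin{claim}
Fix a record and a labelling $g^*$. There are at most $(2Ls)^s$ pairs $(g,J)$ such that $g$ is bad and has this record, $J$ is admissible for $g$, and $\theta_J g = g^*$.
\end{claim}

Since $g = \theta_J g^*$, we only have to count the tuples $J$. Let $I \subsetneq \{1,\ldots,s\}$, and let $\jj$ be a nonempty family of these tuples which all agree on the coordinates in $I$. We will find a set $Z$ of at most $2L$ labels such that every member of $\jj$ has an entry from $Z$ in some coordinate outside $I$. Then $\jj$ is covered by at most $2Ls$ families which agree on one more coordinate. By downward induction on $|I|$, this gives $|\jj| \le (2Ls)^{s-|I|}$, and the case $I = \emptyset$ is the Claim.

Let $e$ be the least recorded stage of any $K_i$ with $i \notin I$. Choose $J \in \jj$ so that the term $D = D_e$ in the run of $g = \theta_J g^*$ comes as early as possible in the ordering of terms. Let $Z$ be the set of $g^*$-labels of the points of $D$. Assume towards a contradiction that $J' \in \jj$ has $j'_i \notin Z$ for all $i \notin I$, and put $g' = \theta_{J'} g^*$. We compute the $g'$-label of a point $x$ of $D$. Here $K_1,\ldots,K_s$ refer to the run of $g$.
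\begin{itemize}
\item Let $x \in K_i$ with $i \in I$. Then $x$ has $g^*$-label $j_i = j'_i$, so $\theta_{J'}$ gives it back its $g$-label.
\item Let $x$ belong to no $K_i$. Its $g$-label is not one of the $\lambda_i(v)$ for its column, and by admissibility it is not an entry of $J$. So this is also its $g^*$-label, and it belongs to $Z$. It follows that it is not an entry of $J'$ either. Again, the $g'$-label of $x$ equals its $g$-label.
\item Let $x \in K_i$ with $i \notin I$. The stage of $K_i$ is at least $e$, and it is not greater, because $K_i$ is fresh and meets $D$. So $K_i$ is a component of $D$. All its points have the $g^*$-label $j_i \in Z$. This label is at least $m$ and is not an entry of $J'$, so it is also their $g'$-label.
\end{itemize}

Thus, under $g'$, each component of $D$ either has the same labels as under $g$, or is dead and holds for every $\tau$. Hence $D$ is possible for $(g',\beta_e)$. The runs of $g$ and $g'$ have the same $\beta_e$, so the $e$-th term in the run of $g'$ comes no later than $D$. By the choice of $J$, it equals $D$.

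Now take $i \notin I$ with recorded stage $e$. The $i$-th fresh component in the run of $g'$ is a component of $D$, and its points have the $g^*$-label $j'_i$. So $j'_i \in Z$. This contradiction proves the Claim.

Counting the pairs $(g,J)$ in two ways, we conclude that
\[\Pr_g[g \textrm{ is bad}] \le \frac{m^{45s}(2Ls)^s}{(n/2)^s} \le \left(\frac{4m^{47}}{n}\right)^s \le n^{-s/2}. \qedhere\]
\end{proof}

\section{Concluding remarks}

Taken together, Theorems \ref{thm:graphs} and \ref{thm:perms} measure the cost of nondeterminism in this setting. For circuits of size $n^{O(q)}$ with $q \le \log n$, each layer multiplies the length of the paths that can be followed through permutations by about $q$. In arbitrary graphs, the same gain takes two layers, and a layer left over contributes at most a constant factor.

The restriction on $k$ in Theorem \ref{thm:graphs} comes from the brute-force treatment of blocks, that is, from the factor $4^u$ in Lemma \ref{lem:blocks}. We do not know whether it is necessary.

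\begin{open}
Does Theorem \ref{thm:graphs} hold for all $k$ up to some power of $n$?
\end{open}

Our constants also deteriorate as $d$ grows, polynomially in Theorem \ref{thm:graphs} and exponentially in Theorem \ref{thm:perms}. For depths close to $\log k$, the arguments above do not improve on \cite{rossman18, cost, rossman24}. It would be interesting to obtain the correct exponents with constants independent of the depth.

\end{document}
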